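\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{IntroThm}{Theorem}
\newtheorem*{IntroCor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{IntroRemark}{Remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{IntroNotConv}{Notation and Conventions}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
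\newcommand{\CH}{\operatorname{CH}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Failure of smoothing for cycles on a complete variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge3$. Using a non-projective Mumford degeneration of abelian varieties, we construct a smooth complete complex variety $X$ of dimension $n$ with a morphism to $\P^1$, such that no smooth subvariety of dimension $d$, $2\le d\le n-1$, dominates $\P^1$. For each such $d$, the classes of smooth subvarieties therefore fail to span the algebraic part of $H_{2d}(X,\Q)$. Thus the smoothing theorems of Hironaka, Kleiman and Koll\'ar--Voisin do not extend from projective to complete varieties, even for surfaces of arbitrarily large codimension and with rational coefficients. The same holds if smoothness is replaced by any fixed bound on multiplicities.
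\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
For a smooth projective complex variety $X$ of dimension $n$, a class in the Chow group $\CH_d(X)$, or in $H_{2d}(X,\Z)$, is called {\em smoothable} if it is an integral linear combination of classes of smooth subvarieties. Borel and Haefliger \cite[\S5.17]{BH} asked whether the homology class of every subvariety is smoothable. For divisors this follows from Bertini's theorem. Hironaka \cite{Hironaka} showed that all of $\CH_d(X)$ is smoothable if $2d<n$ and $d\le3$, and Kleiman \cite{Kleiman} showed the same for $(n-d-1)!\cdot\CH_d(X)$ if $2d\le n+1$. Koll\'ar and Voisin \cite{KV} then proved that all of $\CH_d(X)$ is smoothable whenever
\[
2d<n.
\]
See \cite{Huang} for an extension to algebraic cobordism.

The first counterexample is due to Hartshorne, Rees and Thomas \cite{HRT}, and others were found by Benoist \cite{Benoist} and Benoist--Debarre \cite{BD}. These have $2d\ge n$ and rest on congruences. Benoist and Voisin \cite{BV} have shown that a positive answer with rational coefficients in all dimensions would contradict Hartshorne's conjecture on complete intersections.

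The question makes equally good sense if $X$ is only assumed to be complete. The proofs of the positive results no longer apply, since they use an ample line bundle, either to pull back general translates of Schubert varieties or to form general complete intersections. On the other hand, $X$ has a smooth projective modification. One can smooth a cycle there and push it forward, and one might expect to have enough room to keep it smooth when $n$ is large compared with $d$. As far as we know, the question has remained open for complete varieties throughout the range $2\le d<n/2$, with integral or rational coefficients.

In this paper we give a negative answer for every $d$ with $2\le d\le n-1$.

\begin{IntroThm}\label{IntroThm}
Let $n\ge3$ and $m\ge1$ be integers. There are a smooth complete complex variety $X$ of dimension $n$, a surjective morphism $f:X\to\P^1$ and a finite subset $S\subset f^{-1}(0)$ with the following properties.
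\begin{enumerate}
\item The general fiber of $f$ is an abelian variety, $f^{-1}(0)$ is a reduced normal crossing divisor, and $X\setminus f^{-1}(0)$ is quasi-projective.
\item Let $Z\subset X$ be a subvariety with $f(Z)=\P^1$ and $2\le\dim Z\le n-1$. Then $Z$ has an analytic branch of multiplicity $>m$ at some point of $S$.
\end{enumerate}
\end{IntroThm}

\begin{IntroCor}
Let $X$ be as in Theorem~\ref{IntroThm} and let $2\le d\le n-1$. There is a $d$-dimensional subvariety of $X$ whose class in $H_{2d}(X,\Q)$ is not a $\Q$-linear combination of classes of subvarieties with all multiplicities $\le m$. In particular, no non-zero multiple of its class in $\CH_d(X)$ is smoothable.
\end{IntroCor}

Near $f^{-1}(0)$, our variety is the degeneration of $g$-dimensional abelian varieties, $g=n-1$, that Mumford's construction \cite{Mumford} associates to the standard triangulation of $\R^g$. A subvariety of dimension $e+1$ that dominates $\P^1$ has an $e$-dimensional polyhedral limit in the torus $\R^g/\Z^g$. If the abelian varieties are sufficiently general, the polarization determines the average direction of the faces of this limit. We choose the degeneration so that most faces are nearly parallel to one irrational $e$-plane, which forces the limit to be nearly equidistributed. A bound on multiplicities, however, imposes a divisibility condition on each face that crosses the interior of a simplex. This condition is incompatible with equidistribution.

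Several of these ingredients have been used before. Gubler \cite{Gubler1, Gubler2} introduced the tropicalization of a subvariety of a totally degenerate abelian variety, and combined it with equidistribution on the real torus to prove the Bogomolov conjecture in that case. Constraining cycles on a general abelian variety by their limits in a Mumford degeneration is the basis of a proposal of Kontsevich, described by Zharkov \cite{Zharkov}, and of the work of Engel, de Gaay Fortman and Schreieder \cite{EGS} on the integral Hodge conjecture. The local volume estimate in \S\ref{sec:Limit} is a simple case of those of Boucksom and Jonsson \cite{BJ}. We do not need any results of these papers, and prove what we use directly.

\begin{IntroRemark}
Our theorem has no bearing on the cases of the Borel--Haefliger question that remain open for projective varieties. We also do not decide whether $1$-cycles on every smooth complete variety are smoothable; the argument needs $d\ge2$.
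\end{IntroRemark}

\begin{IntroNotConv}
1. A variety is an integral separated scheme of finite type over $\C$. Subvarieties are closed and integral. If $f:X\to\P^1$ is a morphism, a subvariety $Z\subset X$ is {\em horizontal} if $f(Z)=\P^1$.\\[2pt]
2. We fix integers $g\ge2$ and $m\ge1$. The letter $e$ denotes an integer with $1\le e\le g-1$. We write $\T=\R^g/\Z^g$, and $\langle-,-\rangle$ for the standard bilinear pairing.\\[2pt]
3. We let $z_1,\ldots,z_g$ be the coordinates on $(\C^*)^g$ and put $w_j=\log z_j$. The forms $dw_j$ identify each tangent space of $(\C^*)^g$, or of a quotient by a discrete subgroup, with $V:=\C^g$. We give $V$ the standard Hermitian metric.\\[2pt]
4. We let $\Gr_e$ be the Grassmannian of complex $e$-planes in $V$, and regard a real $e$-plane in $\R^g$ as a point of $\Gr_e$ by complexifying. For $\omega\in\Lambda^eV^\vee$ and $P\in\Gr_e$, we write $|\omega|_P$ for the norm of the restriction of $\omega$ to $P$. Thus $\sum_J|dw_J|_P^2=1$, where $J$ runs over the $e$-element subsets of $\{1,\ldots,g\}$. We call $\omega$ {\em real} if it is a real linear combination of the $dw_J$. For $\chi=(\chi_1,\ldots,\chi_e)$ with $\chi_j\in\Z^g$, we put
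\[
\omega_\chi=d\langle\chi_1,w\rangle\wedge\ldots\wedge d\langle\chi_e,w\rangle.
\]
5. For a real symmetric $g\times g$ matrix $B$ and a real $\omega=\sum_J\omega_Jdw_J$, we put $(\Lambda^eB)(\omega)=\sum_{I,J}\det(B_{I,J})\,\omega_I\omega_J$.
\end{IntroNotConv}

\section{Degenerating abelian varieties}\label{sec:Degen}

Let $t$ be the standard coordinate on $\P^1$, let $\Delta$ be a small disk around $0$, and put $\Delta^*=\Delta\setminus\{0\}$. We shrink $\Delta$ whenever necessary.

\begin{definition}\label{def:Family}
Let $B$ be a positive definite symmetric integral $g\times g$ matrix. A {\em general family of type $B$} is an abelian scheme $A\to C^0$ of relative dimension $g$, over a dense Zariski open subset $C^0\subset\P^1\setminus\{0\}$, with a principal polarization $\theta$, such that:\\[5pt]
i. For some $c\in C^0$, the rational cohomology class of each subvariety of $A_c$ is a multiple of a power of $\theta$.\\[2pt]
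ii. Over $\Delta^*$, the polarized family has a period matrix of the form
\[
\tau(t)=\tau_0(t)+\frac{\log t}{2\pi i}\,B,
\]
with $\tau_0$ holomorphic on $\Delta$. Thus $A|_{\Delta^*}$ is the quotient of $(\C^*)^g\times\Delta^*$ by the action of $\Z^g$ given by
\begin{equation}\label{eqn:Action}
v\cdot(z,t)=\big(t^{Bv}\exp(2\pi i\,\tau_0(t)v)\,z,\ t\big),
\end{equation}
where all operations are taken componentwise.
\end{definition}

\begin{lemma}\label{lem:Family}
Take $\gamma\in\GL_g(\Z)$ and positive integers $k_1,\ldots,k_g$. There is a general family of type $B=\gamma\diag(k_1,\ldots,k_g)\gamma^T$.
\end{lemma}

\begin{proof}
Consider first the Jacobians of the curves $y^2=F(x)$, with $F$ monic and separable of degree $2g+2$. By A'Campo \cite{ACampo}, the monodromy group of this family has finite index in $\Sp_{2g}(\Z)$. The relative Hilbert scheme has countably many components, so for very general $F$ the class of each subvariety of the Jacobian is fixed by a subgroup of finite index. Such a subgroup is Zariski dense in $\Sp_{2g}$, and the invariants of $\Sp_{2g}$ in the exterior algebra of the standard representation are the polynomials in the symplectic form. Hence the Jacobian has property (i) for very general $F$.

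Choose distinct $\alpha_1,\ldots,\alpha_g\in\C\setminus\{0,1\}$ and an integer $K>\max_jk_j$, and put
\[
F_t(x)=x(x-1)\prod_{j=1}^g\big((x-\alpha_j)^2-t^{k_j}\big)+t^KG(x).
\]
Here $\deg G\le2g+1$, and $G$ is chosen so that $F_1$ is very general. Let $C^0$ be the set of $t\in\C$ for which $F_t$ is separable, and let $A\to C^0$ be the family of Jacobians of the curves $y^2=F_t(x)$. Then (i) holds with $c=1$.

The curve over $t=0$ is irreducible and rational, with $g$ nodes. At the $j$th node the family has local equation $x'y'=t^{k_j}$. The $g$ vanishing cycles form half of a symplectic basis. In such a basis, the Picard--Lefschetz formula and the nilpotent orbit theorem \cite{Schmid} give (ii) with the matrix $\diag(k_1,\ldots,k_g)$. A change of symplectic basis replaces $\tau$ by $\gamma\tau\gamma^T$.
\end{proof}

Fix a general family $A\to C^0$ of type $B$. Let $L$ be the pullback of the Poincar\'e bundle by the graph of the polarization. This is a symmetric, relatively ample line bundle on $A$ of class $2\theta$. Taking the closure of $A$ in a projective bundle and resolving singularities, we extend $A$ to a smooth variety $X'$, projective over $\P^1\setminus\{0\}$, on which a power of $L$ extends to a relatively ample line bundle.

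We recall how to fill in the fiber over $0$. A {\em periodic decomposition} is a locally finite polyhedral decomposition $\sD$ of $\R^g$ into rational polytopes that is invariant under translation by $B\Z^g$. Let
\[
q(u)=\tfrac12\langle u,B^{-1}u\rangle.
\]
We call $\sD$ {\em polarizable} if its maximal cells are the domains of linearity of a convex, piecewise affine function $h$ with rational coefficients, such that $h-q$ is $B\Z^g$-periodic.

The cones over the sets $\sigma\times\{1\}\subset\R^{g+1}$, $\sigma\in\sD$, form a fan. Let $Y(\sD)\supset(\C^*)^g\times\C^*$ be the associated toric scheme, locally of finite type over $\C$, with affine charts $U_\sigma$. The character $z^\chi t^a$ corresponds to the affine function $u\mapsto\langle\chi,u\rangle+a$ on $\R^g$. In particular $t$ is a regular function on $Y(\sD)$, and we put $Y(\sD)_\Delta=t^{-1}(\Delta)$.

\begin{theorem}[Mumford]\label{thm:Mumford}
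Let $\sD$ be a periodic decomposition.
\begin{enumerate}
\item The action \eqref{eqn:Action} extends to a free and properly discontinuous action on $Y(\sD)_\Delta$, with $v$ carrying the chart of $\sigma$ to that of $\sigma+Bv$. The quotient is proper over $\Delta$.
\item A periodic subdivision of $\sD$ induces a proper bimeromorphic morphism between the quotients, which is the identity over $\Delta^*$.
\item If $\sD$ is polarizable, a power of $L$ extends to a relatively ample line bundle on $Y(\sD)_\Delta/\Z^g$.
\end{enumerate}
\end{theorem}

See \cite{Mumford}, \cite[Chapter VI, \S1]{FC} and \cite{Kunnemann}, and \cite{Nakamura} for the complex analytic form of the construction. In (3), a multiple of $h$ defines a toric line bundle on $Y(\sD)$ that is ample on each component of $t^{-1}(0)$, and the periodicity of $h-q$ allows it to descend.

Let $X(\sD)$ be the compact complex space over $\P^1$ obtained by gluing $X'$ and $Y(\sD)_\Delta/\Z^g$ along $A|_{\Delta^*}$.

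We will use the standard triangulation $\sD_0$ of $\R^g$, cut out by the hyperplanes $u_j=a$ and $u_j-u_k=a$, $a\in\Z$. It is invariant under all of $\Z^g$. Each $g$-simplex $\sigma$ of $\sD_0$ is unimodular and lies in a unit cube. Its barycentric coordinates $\beta_0,\ldots,\beta_g$ form a basis of the group of integral affine functions on $\R^g$. The corresponding characters $x_0,\ldots,x_g$ identify $U_\sigma$ with $\C^{g+1}$, and
\begin{equation}\label{eqn:Chart}
t=x_0\cdots x_g,\qquad \beta_j\Big(\frac{\Re w}{\log|t|}\Big)=\frac{\log|x_j|}{\log|t|}\quad\text{for }t\in\Delta^*.
\end{equation}

\begin{definition}\label{def:Model}
The {\em standard model} of $A$ is the compact complex manifold $X:=X(\sD_0)$, with its map $f:X\to\P^1$. We let $S\subset f^{-1}(0)$ be the finite set of images of the origins of the charts $U_\sigma\cong\C^{g+1}$.
\end{definition}

By \eqref{eqn:Chart}, $f^{-1}(0)$ is a reduced normal crossing divisor. We postpone the proof of the next statement to \S\ref{sec:Algebraic}.

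\begin{proposition}\label{prop:Algebraic}
Suppose that all eigenvalues of $B$ are $\ge4g$. Then $X$ is a smooth complete variety, $f$ is a morphism, and $X\setminus f^{-1}(0)$ is quasi-projective.
\end{proposition}

\section{Multiplicities and monomials}\label{sec:Mult}

The following lemma is the only place where a bound on multiplicities is used.

\begin{lemma}\label{lem:Minors}
Let $(Z',0)\subset(\C^{g+1},0)$ be an irreducible analytic germ of dimension $d\ge2$ and multiplicity $\le m$. Let $\pi:(\C^d,0)\to(Z',0)$ be a holomorphic map of generic rank $d$. Suppose that, in coordinates $s$ on $\C^d$,
\[
x_j\circ\pi=(\text{unit})\cdot s^{a_j},\qquad a_j\in\N^d,\quad j=0,\ldots,g.
\]
Let $p_J$ denote the $d\times d$ minors of the matrix with rows $a_j$, and suppose that they are all non-zero. Then there is an index $I$ such that $m!\,p_J/p_I\in\Z$ for all $J$.
\end{lemma}

\begin{proof}
Order $\Z^d$ lexicographically, so that $\N^d$ is well-ordered. The map $\pi^*:\sO_{Z',0}\to\C\{s\}$ is injective. Sending a non-zero function $\phi$ to the least exponent that occurs in $\pi^*\phi$ defines a valuation $\val$ on the fraction field $K$ of $\sO_{Z',0}$. Let $\Gamma\subset\Z^d$ be its value group; it contains each $a_j$.

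Since $d\ge2$ and no minor vanishes, the $a_j$ are distinct. Renumber so that $a_0<a_1<\ldots<a_g$, and let $I=\{0,\ldots,d-1\}$. A general $d$-dimensional space of linear forms has a basis
\[
y_j=x_j+\sum_{k\ge d}c_{jk}x_k,\qquad j\in I.
\]
It defines a finite map $(Z',0)\to(\C^d,0)$ whose degree is the multiplicity of $Z'$. Letting $K_0$ be the fraction field of $\C\{y\}$, we thus have $[K:K_0]\le m$.

We have $\val(y_j)=a_j$ for $j\in I$, and these vectors are linearly independent. Distinct monomials in the $y_j$ therefore have distinct values, and the value of a power series in the $y_j$ is the least of the values of its monomials. Hence the value group of $K_0$ is $\Gamma_0=\oplus_{j\in I}\Z a_j$. The ramification index of a finite extension of valued fields is at most the degree, so $\iota:=[\Gamma:\Gamma_0]\le m$. Each $p_J$ is an integer multiple of the covolume of $\Gamma$, which is $|p_I|/\iota$. Thus $\iota\,p_J/p_I\in\Z$, and $\iota$ divides $m!$.
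\end{proof}

We turn this divisibility into a closed condition on a point of $\T$ and an $e$-plane. Fix a $g$-simplex $\sigma_0$ of $\sD_0$. Its interior $\sigma_0^\circ$ maps injectively to $\T$, and we regard it as an open subset of $\T$. Let $\beta=(\beta_0,\ldots,\beta_g):\R^g\to\R^{g+1}$ be its barycentric coordinates, and let $\beta':V\to\C^{g+1}$ be the complexified linear part of $\beta$. The map $\beta'$ is an isomorphism onto the hyperplane of vectors with coordinate sum $0$, while $\beta(u)$ has coordinate sum $1$.

\begin{definition}\label{def:Forbidden}
1. For $u\in\R^g$ and $P\in\Gr_e$, let $p(u,P)\in\P(\Lambda^{e+1}\C^{g+1})$ be the Pl\"ucker point of the $(e+1)$-dimensional subspace $\C\beta(u)+\beta'(P)$.\\[2pt]
2. Let $\sE\subset\P(\Lambda^{e+1}\C^{g+1})$ be the set of points $(p_J)$ such that either some coordinate is zero, or there is an $I$ with $m!\,p_J/p_I\in\Z$ for all $J$.\\[2pt]
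3. Let
\[
\Omega_e=\{(u,P)\in\sigma_0^\circ\times\Gr_e\mid p(u,P)\notin\sE\}\subset\T\times\Gr_e.
\]
\end{definition}

In the complement of the coordinate hyperplanes, $\sE$ is closed and countable. Thus $\sE$ is closed and $\Omega_e$ is open. Note that $\Omega_e$ does not depend on $B$ or on the family $A$.

We call a real $e$-plane $P\subset\R^g$ {\em totally irrational} if $|\omega_\chi|_P\ne0$ for all linearly independent $\chi_1,\ldots,\chi_e\in\Z^g$.

\begin{lemma}\label{lem:Meets}
If $P$ is a totally irrational real $e$-plane, then $\Omega_e$ meets $\T\times\{P\}$.
\end{lemma}

\begin{proof}
Fix a basis $v_1,\ldots,v_e$ of $P$. The coordinates $p_J(u)$ of
\[
\beta(u)\wedge\beta'(v_1)\wedge\ldots\wedge\beta'(v_e)
\]
are affine functions of $u$. Take $j\in J$. At the vertex of $\sigma_0$ where $\beta_j=1$, the function $p_J$ equals, up to sign, the value of $\bigwedge_{k\in J\setminus\{j\}}\beta_k'$ on $(v_1,\ldots,v_e)$. Any $g$ of the integral linear forms $\beta_k'$ are linearly independent, so this value is non-zero. Hence no $p_J$ vanishes identically, and there is a non-empty open subset $U\subset\sigma_0^\circ$ on which none of them has a zero.

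We have $p(u,P)=p(u',P)$ if and only if $u-u'\in P$. Since $e<g$, the map $p(-,P)$ takes uncountably many values on $U$. Only countably many of these lie in $\sE$.
\end{proof}

\section{Balanced measures}\label{sec:Measures}

\begin{definition}\label{def:Balanced}
Let $\mu$ be a Borel probability measure on $\T\times\Gr_e$.\\[5pt]
1. We call $\mu$ {\em balanced} if, for all linearly independent $\chi_1,\ldots,\chi_e\in\Z^g$,
\[
\int\exp(2\pi i\langle\chi_1,u\rangle)\,|\omega_\chi|_P^2\,d\mu(u,P)=0.
\]
2. The {\em moment} of $\mu$ is the quadratic form
\[
Q_\mu(\omega)=\int|\omega|_P^2\,d\mu(u,P)
\]
on the space of real $\omega\in\Lambda^eV^\vee$.\\[2pt]
3. We let $\sK_e$ be the set of moments of the balanced measures $\mu$ with $\mu(\Omega_e)=0$.
\end{definition}

For a real $e$-plane $P$ and a positive definite matrix $B$, define quadratic forms on the same space by
\[
Q_P(\omega)=|\omega|_P^2,\qquad Q_{B,e}(\omega)=\frac{(\Lambda^eB)(\omega)}{\tr\Lambda^eB}.
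\]

\begin{proposition}\label{prop:Compact}
The set $\sK_e$ is compact. If $P_0$ is a totally irrational real $e$-plane, then $Q_{P_0}\notin\sK_e$.
\end{proposition}

\begin{proof}
The probability measures on $\T\times\Gr_e$ form a weakly compact set. Being balanced is a closed condition, and so is vanishing on the open set $\Omega_e$. As $\mu\mapsto Q_\mu$ is continuous, $\sK_e$ is compact.

Suppose that $\mu$ is balanced and $Q_\mu=Q_{P_0}$. If a real $\omega$ vanishes on $P_0$, then $\omega$ vanishes on $P$ for $\mu$-almost all $(u,P)$. Since $P_0$ is real, finitely many such $\omega$ span the annihilator of the line $\Lambda^eP_0$ in $\Lambda^eV^\vee$. Thus $P=P_0$ almost everywhere, and we may regard $\mu$ as a measure on $\T\times\{P_0\}=\T$.

Take $\chi_1\in\Z^g\setminus\{0\}$ and extend it to linearly independent $\chi_1,\ldots,\chi_e\in\Z^g$. As $|\omega_\chi|_{P_0}\ne0$, the balancing condition says that the Fourier coefficient of $\mu$ at $\chi_1$ is zero. Hence $\mu$ is Haar measure on $\T\times\{P_0\}$, and $\mu(\Omega_e)>0$ by Lemma~\ref{lem:Meets}.
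\end{proof}

\begin{corollary}\label{cor:ChoiceB}
There are $\gamma\in\GL_g(\Z)$ and positive integers $k_1,\ldots,k_g$ such that $B=\gamma\diag(k_1,\ldots,k_g)\gamma^T$ has all eigenvalues $\ge4g$ and satisfies
\[
Q_{B,e}\notin\sK_e\qquad\text{for }e=1,\ldots,g-1.
\]
\end{corollary}

\begin{proof}
Outside countably many proper algebraic subsets of the real flag manifold, all members of a complete flag in $\R^g$ are totally irrational. By Proposition~\ref{prop:Compact}, the flags $P_1\subset\ldots\subset P_{g-1}$ with $Q_{P_e}\notin\sK_e$ for all $e$ thus form a non-empty open set. Choose a rational flag in this set, and a basis $\gamma_1,\ldots,\gamma_g$ of $\Z^g$ whose first $e$ members span $P_e$ for each $e$. Let $\gamma$ be the matrix with these columns, and put $k_j=N^{g+1-j}$.

Write $k_J=\prod_{j\in J}k_j$ and $\gamma_J=\bigwedge_{j\in J}\gamma_j$. The Cauchy--Binet formula gives
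\[
Q_{B,e}(\omega)=\frac{\sum_{|J|=e}k_J\,\omega(\gamma_J)^2}{\sum_{|J|=e}k_J\,|\gamma_J|^2}.
\]
As $N\to\infty$, the term $J=\{1,\ldots,e\}$ dominates, so $Q_{B,e}\to Q_{P_e}$. The least eigenvalue of $B$ tends to infinity. Since each $\sK_e$ is closed, any large $N$ will do.
\end{proof}

\section{The limit measure of a horizontal subvariety}\label{sec:Limit}

In this section, $A$ is a general family of type $B$, all eigenvalues of $B$ are $\ge4g$, and $X$ is the standard model. We fix a horizontal subvariety $Z\subset X$ of dimension $e+1$. Choose a resolution of singularities $\pi:\tilde Z\to Z$ such that the fiber $\tilde Z_0$ over $0$ has simple normal crossing support. We may assume that the fibers $\tilde Z_t$, $t\in\Delta^*$, are smooth.

For $t\in\Delta^*$, put $\ell=-\log|t|$ and $H_t=2\pi\Im\tau(t)$. Then
\begin{equation}\label{eqn:H}
H_t=\ell B+O(1)\qquad\text{as }t\to0.
\end{equation}
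The action of $v\in\Z^g$ changes $\Re w$ by $-H_tv$. We therefore have a well-defined map
\[
\lambda_t:A_t\to\T,\qquad\lambda_t=-BH_t^{-1}\Re w\mod\Z^g,
\]
and by \eqref{eqn:H},
\begin{equation}\label{eqn:Lambda}
BH_t^{-1}=\ell^{-1}\big(1+O(\ell^{-1})\big).
\end{equation}

Let $\vol_t$ be the $2e$-dimensional volume on $\tilde Z_t$ induced by the metric on $V$, and let $M_t$ be its total mass. It is carried by the set of points where $\pi:\tilde Z_t\to A_t$ is an immersion. On this set we have the map
\[
\Phi_t(y)=\big(\lambda_t(\pi(y)),\ d\pi(T_y\tilde Z_t)\big)\in\T\times\Gr_e.
\]

\begin{definition}
Let $\mu_t=M_t^{-1}\Phi_{t*}\vol_t$. A {\em limit measure} of $Z$ is a weak limit of the probability measures $\mu_t$ along a sequence $t\to0$.
\end{definition}

The proof of the next lemma shows that $M_t>0$. Limit measures exist since $\T\times\Gr_e$ is compact.

\begin{lemma}\label{lem:Moment}
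The ratio $M_t/\ell^e$ has a positive limit as $t\to0$. Each limit measure $\mu$ has moment $Q_\mu=Q_{B,e}$.
\end{lemma}

\begin{proof}
The restrictions of the cohomology class of $Z$ to the fibers of $A\to C^0$ form a flat section. On each fiber this is the class of a non-zero effective cycle. By Definition~\ref{def:Family}(i), it is $c_Z\theta^{g-e}$ on one fiber, with $c_Z>0$, and hence on all fibers.

Represent $\theta$ by the invariant K\"ahler form on $A_t$, and let $\|-\|_\theta$ be the induced norm on forms. In the basis $dw_j$, the dual metric on $V^\vee$ has matrix $2\pi H_t$. Moreover $\int_{A_t}\theta^g=g!$. Putting $\varepsilon_e=i^{e^2}/2^e$, we find for real $\omega$
\begin{align*}
M_t\,Q_{\mu_t}(\omega)&=\int_{\tilde Z_t}\pi^*(\varepsilon_e\,\omega\wedge\bar\omega)=c_Z\int_{A_t}\varepsilon_e\,\omega\wedge\bar\omega\wedge\theta^{g-e}\\
&=c_Z(g-e)!\,\|\omega\|_\theta^2=c\cdot(\Lambda^eH_t)(\omega),
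\end{align*}
with $c>0$ independent of $t$ and $\omega$. Summing over $\omega=dw_J$ gives $M_t=c\tr\Lambda^eH_t$. Both assertions now follow from \eqref{eqn:H}.
\end{proof}

\begin{lemma}\label{lem:Balanced}
Each limit measure of $Z$ is balanced.
\end{lemma}

\begin{proof}
Take linearly independent $\chi_1,\ldots,\chi_e\in\Z^g$ and put $\zeta_j=\langle\chi_j,w\rangle$. Then
\[
\varepsilon_e\,\omega_\chi\wedge\bar\omega_\chi=d\Re\zeta_1\wedge\alpha,\qquad\alpha:=d\Im\zeta_1\wedge\bigwedge_{j\ge2}(d\Re\zeta_j\wedge d\Im\zeta_j),
\]
and $\alpha$ is a closed form on $A_t$. Let $\psi_t=\exp(2\pi i\langle\chi_1,\lambda_t\rangle)$, a function on $A_t$. By \eqref{eqn:Lambda}, the exact form $-\frac{\ell}{2\pi i}\,d(\psi_t\alpha)$ differs from $\psi_t\,d\Re\zeta_1\wedge\alpha$ by a form of norm $O(\ell^{-1})$, uniformly on $A_t$, for the metric on $V$. Integrating over $\tilde Z_t$, applying Stokes' theorem and dividing by $M_t$, we get
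\[
\int\exp(2\pi i\langle\chi_1,u\rangle)\,|\omega_\chi|_P^2\,d\mu_t=O(\ell^{-1}).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:Support}
Suppose that each analytic branch of $Z$ at each point of $Z\cap S$ has multiplicity $\le m$. Then $\mu(\Omega_e)=0$ for each limit measure $\mu$ of $Z$.
\end{proposition}

\begin{proof}
Let $\psi:\T\times\Gr_e\to[0,1]$ be continuous, with compact support in $\Omega_e$. By Lemma~\ref{lem:Moment}, it suffices to show that
\begin{equation}\label{eqn:Goal}
\int_{\tilde Z_t}\psi\circ\Phi_t\ d\vol_t=o(\ell^e).
\end{equation}

Take $y\in\tilde Z_0$. Choose coordinates $s_0,\ldots,s_e$ centered at $y$ with
\[
t=s_0^{b_0}\cdots s_r^{b_r},\qquad b_k\ge1,\quad r\le e.
\]
Let $W$ be a small polydisk around $y$, of radius $<1$ and relatively compact in the coordinate chart, and put $W_t=W\cap\tilde Z_t$. By Theorem~\ref{thm:Mumford}(1), we may lift $\pi$ near the closure of $W$ to a chart $U_\sigma\cong\C^{g+1}$, with $\sigma$ a $g$-simplex. Since $t=x_0\cdots x_g$, we have
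\[
x_j\circ\pi=(\text{unit})\cdot s^{a_j},\qquad a_j\in\N^{r+1},\qquad\textstyle\sum_ja_j=b:=(b_0,\ldots,b_r).
\]
On $W_t$, the forms $\pi^*dw_j$ are linear combinations of the $\pi^*d\log x_k$, and we have $\sum_kb_k\,ds_k/s_k=0$. Thus there are bounded holomorphic functions $\phi_J$ on $W$ with
\[
\pi^*dw_J|_{W_t}=\phi_J\,\eta,\qquad\eta:=\frac{ds_1}{s_1}\wedge\ldots\wedge\frac{ds_r}{s_r}\wedge ds_{r+1}\wedge\ldots\wedge ds_e.
\]
On $W_t$, the measure $\vol_t$ is $\big(\sum_J|\phi_J|^2\big)\,\varepsilon_e\,\eta\wedge\bar\eta$. The map $(s_1,\ldots,s_e)$ is at most $b_0$-to-one on $W_t$, and $|t|\le|s_k|<1$ there for $k\le r$. Hence
\begin{equation}\label{eqn:Volume}
\vol_t(W_t)\le b_0(2\pi)^e\,\ell^r\sup_W\sum_J|\phi_J|^2.
\end{equation}
In particular, if $r<e$, then $W$ contributes $o(\ell^e)$ to \eqref{eqn:Goal}.

There are only finitely many points $y$ with $r=e$. For such a point, let $a$ be the $(g+1)\times(e+1)$ matrix with rows $a_j$. Let $\beta$ be the barycentric coordinates of $\sigma$, with linear part $\beta'$. In the frames $s_k\partial/\partial s_k$ and $x_j\partial/\partial x_j$, the differential of $\pi$ is a holomorphic matrix on $W$, with value $a$ at $y$. In these frames the tangent spaces of $W_t$ are all equal to
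\[
b^\perp=\{\rho\in\C^{e+1}\mid\langle b,\rho\rangle=0\},
\]
and a tangent vector $v\in V$ to $A_t$ has coordinates $\beta'(v)$. Since $\sum_ja_j=b$, we have $\ker a\subset b^\perp$. There are two cases.\\[5pt]
{\bf Case 1}. The matrix $a$ has rank $\le e$. Then $a$ is not injective on $b^\perp$, so all $\phi_J$ vanish at $y$. Given $\epsilon>0$, it follows from \eqref{eqn:Volume} that $\vol_t(W_t)\le\epsilon\ell^e$ after shrinking $W$.\\[5pt]
{\bf Case 2}. The matrix $a$ has rank $e+1$. Let $P_y\in\Gr_e$ be the plane with $\beta'(P_y)=a(b^\perp)$, and let $\delta_y\subset\sigma$ be the simplex
\[
\delta_y=\{u\in\R^g\mid\beta(u)\in a(\R_{\ge0}^{e+1})\}.
\]
We claim that the image of $\delta_y\times\{P_y\}$ in $\T\times\Gr_e$ is disjoint from $\Omega_e$.

Indeed, suppose that $u\in\delta_y$ maps to $\sigma_0^\circ\subset\T$. Then $\sigma$ is a $\Z^g$-translate of $\sigma_0$, and $u$ lies in its interior. We identify the two simplices by this translation. All $\beta_j(u)$ are positive, so all rows $a_j$ are non-zero. Thus the lift of $\pi$ sends $y$ to the origin of $U_\sigma$, and $\pi(y)\in S$. Moreover,
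\[
\C\beta(u)+\beta'(P_y)=a(\C^{e+1}),
\]
so the coordinates of $p(u,P_y)$ are the maximal minors of $a$. The germ of $\pi$ at $y$ maps to a branch of $Z$, with generic rank $e+1\ge2$. Either some minor vanishes or Lemma~\ref{lem:Minors} applies to this branch. In both cases $p(u,P_y)\in\sE$, proving the claim.

At a point of $W_t$, put $\rho_k=\log|s_k|/\log|t|$. Then $\rho_k\ge0$ and $\langle b,\rho\rangle=1$, and \eqref{eqn:Chart} gives
\[
\beta(-\Re w/\ell)=a\rho+O(\ell^{-1}).
\]
With \eqref{eqn:Lambda}, this shows that $\lambda_t(\pi(W_t))$ lies within distance $O(\ell^{-1})$ of the image of $\delta_y$. The second component of $\Phi_t$ is uniformly close to $P_y$ on $W_t$ if $W$ is small. By the claim, $\psi\circ\Phi_t$ therefore vanishes on $W_t$ for small $W$ and small $t$.\\[5pt]
Finitely many of the neighborhoods $W$ cover $\tilde Z_0$, and hence cover $\tilde Z_t$ for small $t$. The number of points in Case 1 does not depend on $\epsilon$. Letting $\epsilon\to0$ proves \eqref{eqn:Goal}.
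\end{proof}

\section{The non-smoothing theorem}\label{sec:Main}

The following result, with $g=n-1$, gives Theorem~\ref{IntroThm}.

\begin{theorem}\label{thm:Main}
Let $B$ be as in Corollary~\ref{cor:ChoiceB}, let $A$ be a general family of type $B$, and let $X$ be its standard model. Then $X$ is a smooth complete variety of dimension $g+1$. Each horizontal subvariety $Z\subset X$ with $2\le\dim Z\le g$ has an analytic branch of multiplicity $>m$ at some point of $S$.
\end{theorem}

\begin{proof}
The family $A$ exists by Lemma~\ref{lem:Family}, and $X$ is a smooth complete variety by Proposition~\ref{prop:Algebraic}. Let $Z$ be horizontal of dimension $e+1$, and suppose that it has no branch of multiplicity $>m$ at a point of $S$. Let $\mu$ be a limit measure of $Z$. Then $\mu$ is balanced by Lemma~\ref{lem:Balanced}, and $\mu(\Omega_e)=0$ by Proposition~\ref{prop:Support}. Thus $Q_\mu\in\sK_e$. But $Q_\mu=Q_{B,e}$ by Lemma~\ref{lem:Moment}, contrary to the choice of $B$.
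\end{proof}

We deduce a slightly stronger form of the corollary stated in the introduction.

\begin{corollary}\label{cor:Main}
Let $X$ be as in Theorem~\ref{thm:Main}, let $n=\dim X$, and let $2\le d\le n-1$. Let $R_d\subset H_{2d}(X,\Q)$ be the span of the classes of all $d$-dimensional subvarieties $Z$ that satisfy one of the following conditions:
\begin{enumerate}
\item[(a)] each branch of $Z$ at each point of $Z\cap S$ has multiplicity $\le m$;
\item[(b)] $d\ge3$ and $Z$ is a projective variety.
\end{enumerate}
Then $X$ has horizontal subvarieties of dimension $d$, and none of them has its class in $R_d$.
\end{corollary}

\begin{proof}
The closure of a general $d$-dimensional linear section of the quasi-projective variety $X\setminus f^{-1}(0)$ is horizontal.

Identify $H_{2d}(X,\Q)$ with $H^{2n-2d}(X,\Q)$, and define
\[
\deg_f(\alpha)=\int_{A_c}\alpha|_{A_c}\cup\theta^{d-1},\qquad c\in C^0.
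\]
This does not depend on $c$. It is positive on the class of a horizontal subvariety, because $\theta$ is ample. It is zero on the class of a subvariety of a fiber, as we see by taking $A_c$ to be another fiber. It thus suffices to show that a subvariety satisfying (a) or (b) is not horizontal.

For (a), this is Theorem~\ref{thm:Main}. Suppose that $Z$ is horizontal and projective, of dimension $d\ge3$. A general two-dimensional linear section of $Z$ is then a horizontal surface that misses the finite set $S$, and this again contradicts Theorem~\ref{thm:Main}.
\end{proof}

\begin{remark}
1. Condition (a) holds for smooth subvarieties, for images of smooth complete varieties under unramified morphisms, and for all subvarieties that miss $S$.\\[2pt]
2. By Chow's lemma and resolution of singularities, there is a birational morphism $\hat X\to X$, with $\hat X$ smooth and projective, that is an isomorphism over $X\setminus f^{-1}(0)$. For $2d<n$, the group $\CH_d(\hat X)$ is generated by smooth subvarieties \cite{KV}, and it maps onto $\CH_d(X)$. Theorem~\ref{thm:Main} says that, for $d\ge2$, the image of every horizontal one of these subvarieties is singular at a point of $S$.
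\end{remark}

\section{Algebraicity of the standard model}\label{sec:Algebraic}

It remains to prove Proposition~\ref{prop:Algebraic}. We do this by covering $X$ with open subsets of projective models. We assume throughout that all eigenvalues of $B$ are $\ge4g$.

\begin{lemma}\label{lem:Polarizable}
Each $g$-simplex $\sigma$ of $\sD_0$ is a cell of some polarizable periodic decomposition $\sD_\sigma$.
\end{lemma}

\begin{proof}
Let $c$ be a vertex of $\sigma$, let $\beta_0,\ldots,\beta_g$ be the barycentric coordinates of $\sigma$, and put $\phi=\max(0,-\beta_0,\ldots,-\beta_g)$. The zero set of $\phi$ is $\sigma$. For a rational $\epsilon>0$ and $v\in\Z^g$, put
\[
h_v(u)=q(u)-q(u-c-Bv)+\epsilon\,\phi(u-Bv),\qquad h=\max_{v\in\Z^g}h_v.
\]
Each $h_v$ is convex and piecewise affine, with rational coefficients. The maximum is locally finite, since $q$ is positive definite and $\phi$ has linear growth. The function $h-q$ is $B\Z^g$-periodic, hence bounded, so the domains of linearity of $h$ are bounded. They define a polarizable periodic decomposition $\sD_\sigma$.

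For $u\in\sigma$ we have $|u-c|\le\sqrt g$. Thus, for $v\ne0$,
\[
q(u-c-Bv)-q(u-c)=\tfrac12\langle v,Bv\rangle-\langle v,u-c\rangle\ge2g|v|^2-\sqrt g\,|v|\ge|v|^2.
\]
There is a constant $C$ with $\phi(u-Bv)\le C|v|$ for all $u\in\sigma$ and all $v$. If $\epsilon C<1$, it follows that $h_0>h_v$ on $\sigma$ for all $v\ne0$. Hence $h=h_0$ in a neighborhood of $\sigma$. As $h_0$ is the sum of $\epsilon\phi$ and an affine function, $\sigma$ is a cell of $\sD_\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Algebraic}]
Let $\sigma$ be a $g$-simplex of $\sD_0$. By Theorem~\ref{thm:Mumford}(3) and the choice of $X'$, a power of $L$ extends to a line bundle on $X(\sD_\sigma)$ that is ample relative to $\P^1$. Twisting by a large power of $\sO_{\P^1}(1)$ shows that $X(\sD_\sigma)$ is a projective variety.

For a periodic decomposition $\sD$ having $\sigma$ as a cell, consider the open subset
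\[
X_\sigma=X'\cup\Big(\bigcup_{v\in\Z^g}U_{\sigma+Bv}\cap t^{-1}(\Delta)\Big)\Big/\Z^g
\]
of $X(\sD)$. It does not depend on $\sD$. Its complement is the image of a closed union of torus orbits, and so is a closed analytic subset. Taking $\sD=\sD_\sigma$ and applying Chow's theorem gives $X_\sigma$ the structure of a smooth quasi-projective variety. Taking $\sD=\sD_0$, we see that finitely many $X_\sigma$ cover $X$.

In the same way, an intersection $X_\sigma\cap X_{\sigma'}\subset X$ is Zariski open in both $X(\sD_\sigma)$ and $X(\sD_{\sigma'})$. Apply Theorem~\ref{thm:Mumford}(2) to a common subdivision of $\sD_\sigma$ and $\sD_{\sigma'}$. This shows that the identity map of $X_\sigma\cap X_{\sigma'}$ extends to a bimeromorphic map between the two projective varieties, which is birational by Chow's theorem. A rational map that is holomorphic on a smooth open set is regular there, so the two algebraic structures on $X_\sigma\cap X_{\sigma'}$ agree.

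The $X_\sigma$ therefore glue to a smooth connected scheme of finite type over $\C$ with associated complex manifold $X$. As $X$ is Hausdorff and compact, this scheme is separated and proper \cite[Expos\'e XII, \S3]{SGA1}. The map $f$ is algebraic on each $X(\sD_\sigma)$, and $X\setminus f^{-1}(0)$ is Zariski open in each of them.
\end{proof}

\end{document}
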